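\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Cat}{\mathrm{Cat}}
\newcommand{\cro}{\mathrm{cr}}
\newcommand{\lk}{\mathrm{lk}}
\newcommand{\cyc}{\mathrm{cyc}}

\begin{document}

\title{Counting juggler's friezes, and the cohomology of frieze varieties}
\author{Claude}
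\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the juggler's friezes of every shape over every finite field and over
$\Z/N\Z$. This includes the tame $\SL(k)$-friezes of height $h$, for all $k$ and
$h$. We then compute the mixed Hodge polynomial of the moduli space of cyclic
complex $\SL(k)$-friezes, as a coefficient in the logarithm of a series of
$q,t$-Catalan polynomials. As a consequence, the conjecture of Hausel, Mereb and
Wong on wild character varieties holds on the projective line with one pole, in
every rank and for every pole order.
\end{abstract}

\maketitle

A tame $\SL(k)$-frieze of height $h$ is a strip of numbers, bordered by $1$s, whose
$k\times k$ diamonds have determinant $1$ and whose $(k+1)\times(k+1)$ diamonds have
determinant $0$. Docampo and Muller \cite{DM} let the lower border follow a juggling
function, and identified the resulting \emph{juggler's friezes} with a subvariety of
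a positroid variety. Since the work of Conway and Coxeter, the first question about a
family of friezes has been how many there are. We answer it over finite fields and
over $\Z/N\Z$, and we answer its topological refinement over $\C$. The problem of
\cite{DM} on \emph{positive integral} friezes is not addressed here.

The difficulty is measured by $c=\gcd(k,h)$. If $c=1$, the variety of
$\SL(k)$-friezes is a torus quotient of the largest positroid stratum. Galashin and
Lam \cite{GL} showed that its point count and its cohomology are given by the
rational $q,t$-Catalan number. If $c>1$, the friezes come instead from one special,
often singular, fiber of a map from that stratum to a torus of dimension $c-1$. Here
counts were known for $k=2$, over finite fields \cite{MG} and finite rings
\cite{BC,SvSZ}, and for $k=3,4$ over finite fields \cite{Su}. We treat every $c$.
\begin{itemize}
\item The number of juggler's friezes of any shape is an explicit character sum
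(Theorem~\ref{A}).
\item For $\SL(k)$-friezes, this sum is a coefficient of an explicit power series
(Theorem~\ref{B}).
\item The moduli space of cyclic $\SL(k)$-friezes has no odd compactly supported
cohomology, and its mixed Hodge polynomial has a closed generating function
(Theorem~\ref{C}).
\item The conjecture of \cite{HMW} holds in genus zero with one pole
(Theorem~\ref{D}).
\end{itemize}
The point count specialization of that conjecture is proven in \cite{HMW}. To our
knowledge, the full conjecture was open for this family in general rank.

Several ideas are borrowed. The passage from juggling patterns to chains of flags
comes from \cite{STWZ,CGGS}. Over a field, the factorization in
Lemma~\ref{split} is a known feature of Yokonuma--Hecke algebras \cite{JP}, which
are also the counting tool of \cite{HMW}. The modules $\HH$ in
Section~\ref{sec:C} are modeled on the $y$-ified link homology of Gorsky and
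Hogancamp \cite{GH}, and Mellit \cite{Me} also studies character varieties in
families over a torus. The exactness argument in Section~\ref{sec:C} is Atiyah's
\cite[Lecture 7]{At}, with logarithms of monodromy in place of equivariant
parameters.

Section 1 fixes the definitions. Sections 2 and 3 state the results, with examples.
All of the proofs are in Section 4.

\section{Juggler's friezes over a ring}

\subsection{Friezes as recurrences}

A \textbf{juggling function} of period $n$ is a bijection $\pi:\Z\to\Z$ with
$a\le\pi(a)\le a+n$ and $\pi(a+n)=\pi(a)+n$. Its fixed points are \textbf{loops},
and its infinite orbits are \textbf{balls}. We assume that there are $h\ge1$ balls.
The \textbf{window} $J_a=\{b : b\le a<\pi(b)\}$ contains one element of each ball. A
\textbf{crossing} is a pair $(a,b)$ with $\pi^{-1}(a)<b<a<\pi(b)$.

Let $R$ be a commutative ring. A \textbf{recurrence of shape $\pi$} is an
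$n$-periodic system of equations
\begin{equation}\label{rec}
x_a=\rho_a\,x_{\pi^{-1}(a)}+\sum_{b\,:\,(a,b)\text{ is a crossing}}z_{a,b}\,x_b
\qquad(\rho_a\in R^\times,\ z_{a,b}\in R),
\end{equation}
one for each non-loop $a$, together with $x_a=0$ for each loop. A solution is freely
determined by its values on any one window.

\begin{defn}
A \textbf{$\pi$-frieze} over $R$ is a recurrence of shape $\pi$ in which
\[ \rho_a=-(-1)^{s(a)},\qquad s(a)=\#\{b:\pi^{-1}(a)<b,\ \pi(b)<a\}, \]
and all of whose solutions satisfy $x_{a+n}=(-1)^{n-h-1}x_a$. The interior entries of
the frieze are the $-z_{a,b}$.
\end{defn}

Over a field, this agrees with the definition by determinants \cite[\S5.2]{DM}. The
\textbf{uniform} function $\pi(a)=a+h$, with $n=k+h$, gives the tame
$\SL(k)$-friezes of height $h$ over any $R$. Indeed, the determinant identities of
\cite[\S5.1]{DM} involve no division. They turn the diamond conditions into the
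condition above for the solutions with $h$ consecutive values $0,\dots,0,1$, and
these solutions span.

\subsection{Colors and linking numbers}

The \textbf{colors} of $\pi$ are its orbits on the non-loop residues modulo $n$.
Number them $1,\dots,c$, and let $h_i$ be the number of balls of color $i$. Let
$\cro(i,j)$ be the number of crossings $(a,b)$ in one period with $a$ of color $i$
and $b$ of color $j$, and let $\cro$ be their total. Put
\[ \lk(i,j)=\cro(i,j)-h_ih_j\quad(i\ne j),\qquad D=\cro+c-h^2. \]
The \textbf{linking number} $\lk(i,j)$ is symmetric, by Lemma~\ref{basic}. For a set
$I$ of colors, $\pi_I$ is the juggling function that agrees with $\pi$ on the colors
in $I$ and has loops elsewhere.

\begin{ex}\label{uniform}
Let $\pi$ be uniform, with $(k,h)=(ck_0,ch_0)$ and $k_0,h_0$ coprime and positive.
The colors are the residues modulo $c$, and every linking number is $k_0h_0$. After
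its loops are deleted, $\pi_I$ is uniform with parameters $(|I|k_0,|I|h_0)$. Finally,
$D=2\delta_c$, where
\[ \delta_c=\tfrac12(kh-k-h+c),\qquad\text{so that}\qquad
\delta_c=\delta_j+\delta_{c-j}+k_0h_0\,j(c-j). \]
\end{ex}

\subsection{Relation to positroid varieties}

Call a recurrence \textbf{closed} if all of its solutions are $n$-periodic. Over a
field, taking the solution space identifies the closed recurrences of shape $\pi$
with the points of the open positroid variety $\Pi_\pi\subset\mathrm{Gr}(h,n)$ of
\cite{KLS}. The \textbf{holonomy} of a closed recurrence is the point
$\mu\in(R^\times)^c$ given by
\[ \mu_i=(-1)^{h_i-1}\prod_{a\bmod n\text{ of color }i}\rho_a. \]
Rescaling the $x_a$ by $n$-periodic units preserves $\mu$, and changes the $\rho_a$
arbitrarily subject to this. So, for finite $R$, the number $F(\mu)$ of closed
recurrences with given $\rho_a$ depends only on $\mu$. For $R=\F_q$, put
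\begin{equation}\label{density}
p_\pi(q)=q^{-D}\sum_\mu F(\mu)=q^{-D}(q-1)^{c-n'}\,|\Pi_\pi(\F_q)|,
\end{equation}
where $n'$ is the number of non-loops in a period. This is a known quantity, since
$|\Pi_\pi(\F_q)|$ is a Kazhdan--Lusztig $R$-polynomial; see \cite{GL}.

\section{Counting friezes}

In this section, $R$ is a finite local principal ideal ring, with maximal ideal
$\m$, residue field $\F_q$ and $|R|=q^m$. The main examples are $\F_q$ and
$\Z/p^m\Z$. Counts over $\Z/N\Z$ follow by the Chinese remainder theorem.

\subsection{Counting juggler's friezes}

Put $U^0=R^\times$ and $U^j=1+\m^j$ for $j\ge1$. For a complex character $\theta$ of
$R^\times$, put $N(\theta)=q^j$, where $j$ is least such that $\theta$ is trivial on
$U^j$. A tuple $\chi=(\chi_1,\dots,\chi_c)$ of characters defines a partition
$P(\chi)$ of the colors, in which $i$ and $j$ share a block when $\chi_i=\chi_j$.

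\begin{thmA}\label{A}
For every juggling function $\pi$, the number of $\pi$-friezes over $R$ is
\[ \frac{|R|^{D}}{|R^\times|^c}\sum_{\chi}\ \prod_{i<j}
\left(\frac{\chi_i(-1)\chi_j(-1)}{N(\chi_i/\chi_j)}\right)^{\lk(i,j)}
\prod_{I\in P(\chi)}p_{\pi_I}(q). \]
\end{thmA}

\subsection{Counting $\SL(k)$-friezes}

Fix coprime $k_0,h_0\ge 1$ and let $(k,h)=(ck_0,ch_0)$. Consider the cofinite sets
$\Gamma\subset\Z_{\ge0}$ that are stable under adding $k$ and $h$. Following
\cite{GMV}, put
\[ \mathrm{area}(\Gamma)=|\Z_{\ge0}\smallsetminus\Gamma|,\qquad
\mathrm{codinv}(\Gamma)=\sum_{g\in\Gamma,\ g-k\notin\Gamma}
\big|\{g,\dots,g+h-1\}\smallsetminus\Gamma\big|, \]
\[ \Cat_c(q,t)=(1-q)^c\sum_\Gamma
q^{\mathrm{area}(\Gamma)}\,t^{\delta_c-\mathrm{codinv}(\Gamma)},\qquad \Cat_0=1. \]
These are polynomials, and $\Cat_1$ is the rational $q,t$-Catalan number of
$(k_0,h_0)$.

Let $\Theta$ be the linear operator on power series with
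$\Theta(x^j)=q^{\delta_j}x^j$. Define
\[ \Psi=\sum_{j\ge0}\Cat_j(q,q^{-1})\frac{x^j}{j!},\qquad
\Phi_1=\Psi^{\,q-1},\qquad \Phi_{j+1}=(\Theta\Phi_j)^q. \]
One case needs a modification. Suppose that $c$ is even, $k_0h_0$ is odd, and
$2R=\m^e$ with $0\le e<m$. Then, in forming $\Phi_{e+1}$, replace the series $f(x)$
being raised to a power by $\sqrt{f(x)f(-x)}$.

\begin{thmA}\label{B}
The number of tame $\SL(k)$-friezes of height $h$ over $R$ is
$|R|^{\delta_c}\,|R^\times|^{-c}$ times the coefficient of $x^c/c!$ in $\Phi_m$.
\end{thmA}

\begin{ex}
Write $M=(1-q)(1-t)$. For $k_0=h_0=1$,
\[ \Cat_1=1,\qquad \Cat_2=1-M,\qquad \Cat_3=1-3M+(q+t+2)M^2. \]
There are therefore $q^4+4q^3-5q^2+1$ tame $\SL(3)$-friezes of height $3$ over
$\F_q$. For $R=\Z/4\Z$ we get
$\Phi_2=(1+x+3\frac{x^2}{2}+29\frac{x^3}{6}+\cdots)^2$, so there are
$8\cdot76=608$ such friezes.
\end{ex}

\section{The cohomology of friezes}

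From now on $H^*_!$ denotes rational cohomology with compact support. In this section
$R=\C$ and $\pi$ is uniform, as in Example~\ref{uniform}. We write $\Pi_c$ for
$\Pi_\pi$.

\subsection{Cyclic friezes}

Given a recurrence, draw an arrow from the color of $a$ to the color of $b$ whenever
$z_{a,b}\ne0$. The recurrence is \textbf{cyclic} if every color can be reached from
color $1$. This is a stability condition in the sense of \cite{Ki} for the rescaling
action of $T=(\C^\times)^n$. The group $T/\C^\times$ acts freely on the cyclic locus
$\Pi_c^\cyc$, with local slices given by normalizing coefficients along a spanning
tree. Let $\mathcal N_c$ be the quotient variety. By Lemma~\ref{basic}, the holonomy
is a map
\[ \mu:\mathcal N_c\longrightarrow
\TT_0=\{\mu\in\TT:\mu_1\cdots\mu_c=1\},\qquad \TT=(\C^\times)^c. \]
We write $\mathcal F_c(\mu)$ for its fibers.

The same lemma shows that the fiber over $\mu_i=(-1)^{k_0h_0(c-1)}$ is the
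\textbf{moduli space of cyclic $\SL(k)$-friezes} of height $h$, taken up to the
rescalings $z_{a,b}\mapsto t_at_b^{-1}z_{a,b}$ with $t$ of period $c$. When $c=1$, it
is the variety of all $\SL(k)$-friezes of height $h$.

For a vector space graded by degree $d$ and weight $w$, let $\mathsf P$ be its Hilbert
series, in which a basis vector contributes $q^{d/2}t^{(d-w)/2}$. Using the weight
filtration, define the normalized mixed Hodge polynomial
\[ \mathcal P_c(q,t)=q^{-(\delta_c-c+1)}\;
\mathsf P\big(H^*_!(\mathcal F_c(\mu))\big). \]

\begin{thmA}\label{C}
For every $\mu\in\TT_0$, the groups $H^d_!(\mathcal F_c(\mu))$ vanish for odd $d$. The
polynomial $\mathcal P_c$ does not depend on $\mu$, and with $M=(1-q)(1-t)$,
\[ \sum_{c\ge1}(-1)^{c-1}\,\mathcal P_c(q,t)\,\frac{x^c}{c!}
=M\log\left(\sum_{c\ge0}\frac{\Cat_c(q,t)}{M^c}\,\frac{x^c}{c!}\right). \]
\end{thmA}

The case $c=1$ is the theorem of Galashin and Lam. For all $c$, the theorem shows that
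the polynomials defined by the right-hand side have nonnegative coefficients.

\begin{ex}
For $k_0=h_0=1$, we get $\mathcal P_2=1$, $\mathcal P_3=q+t+2$, and
\[ \mathcal P_4=q^3+q^2t+qt^2+t^3+3q^2+4qt+3t^2+6q+6t+6. \]
For cyclic $\SL(4)$-friezes of height $4$, the groups $H^d_!$ thus have dimensions
$16,11,4,1$ in degrees $d=6,8,10,12$.
\end{ex}

\subsection{Relation to wild character varieties}

Let $r\ge2$. Let $d$ be a diagonal $h\times h$ matrix of determinant $1$, such that no
nonempty proper subset of its diagonal entries has product $1$. Consider
\[ \mathcal M_{h,r}=\{(S_1,\dots,S_{2r}):S_1\cdots S_{2r}=d\}\,/\,
\text{diagonal conjugation}, \]
where the $S_i$ are alternately upper and lower unitriangular. This is the generic wild
character variety of rank $h$ on $\mathbb P^1$ with one pole, of order $r+1$ and with
regular semisimple leading term. Its dimension is $(h-1)((r-1)h-2)$.

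Let $\widetilde H_\lambda$ be the modified Macdonald polynomial. Taking products over
the cells of $\lambda$, with arm $a$ and leg $l$, put $T_\lambda=\prod q^at^l$ and
$w_\lambda=\prod(q^a-t^{l+1})(t^l-q^{a+1})$. Define $\mathbb H_{h,r}(q,t)$ by
\[ \sum_{h\ge1}(-1)^{h-1}\,\mathbb H_{h,r}\,\frac{x^h}{h!}
=M\log\left(\sum_\lambda
\frac{T_\lambda^{\,r}\,\langle\widetilde H_\lambda,p_1^{|\lambda|}\rangle}{w_\lambda}\,
\frac{x^{|\lambda|}}{|\lambda|!}\right). \]

\begin{thmA}\label{D}
For all $h\ge1$ and $r\ge2$,
\[ \sum_{i,p}\dim\mathrm{gr}^W_{2p}H^i_!(\mathcal M_{h,r})\,u^pv^i
=(uv^2)^{\frac12\dim\mathcal M_{h,r}}\;\mathbb H_{h,r}(uv^2,u^{-1}). \]
\end{thmA}

This is the main conjecture of \cite{HMW} for these varieties. That paper uses a
plethystic logarithm, which becomes an ordinary logarithm on the multilinear
coefficient needed here.

\section{Proofs of the theorems}

\subsection{From recurrences to flags}

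Identify $G=\mathrm{GL}_h(R)$ with the set of bases $(u_1,\dots,u_h)$ of $R^h$. Let
$A_i(z)$ be the matrix whose right action is the move
\[ (u_i,u_{i+1})\longmapsto(u_{i+1},\,u_i+zu_{i+1}). \]
For a word $\gamma=i_1\cdots i_\ell$, put
$A_\gamma(z)=A_{i_1}(z_1)\cdots A_{i_\ell}(z_\ell)$. A braid move on $\gamma$ only
reparametrizes this family. For example, the words $121$ and $212$ both produce each
basis $(u_3,\,u_2+\alpha u_3,\,u_1+\beta u_2+\beta'u_3)$ exactly once. Let
$B\supset U$ be the lower triangular and lower unitriangular subgroups. The coset $gB$
records the flag of spans $\langle u_i,\dots,u_h\rangle$.

Given a recurrence, let $v_a\in R^h$ list the values at $a$ of a basis of solutions.
Order the basis $(v_b)_{b\in J_a}$ by decreasing $b$. If $a$ is not a loop, then $v_a$
comes first. It is followed by those $v_b$ for which $(a,b)$ is a crossing; say there
are $p$ of them. By \eqref{rec}, the \textbf{block} of moves $1,2,\dots,p$ with
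parameters $-z_{a,b}$ produces the basis for $J_{a-1}$, except that $v_{\pi^{-1}(a)}$
is multiplied by $\rho_a$.

Let $\gamma$ be the concatenation of these blocks for $a=n,\dots,1$. It has length
$\ell=\cro$. Each position carries a ball, and hence a color, and each letter exchanges
two balls. For $d\in B$, let $\mu(d)_i$ be $(-1)^{h_i-1}$ times the product of the
diagonal entries of $d$ in the positions of color $i$ in $J_n$.

\begin{lemma}\label{basic}
\begin{enumerate}
\item $\cro(i,j)=\cro(j,i)$, and $\cro(i,i)\equiv h_i-1\pmod 2$.
\item Closed recurrences with given $\rho_a$ of holonomy $\mu$ correspond to the
solutions of $A_\gamma(z)=d$, for any diagonal $d$ with $\mu(d)=\mu$. If there are
any, then $\mu_1\cdots\mu_c=1$.
\item Up to sign changes, the $\pi$-friezes are the closed recurrences with certain
fixed $\rho_a$, whose holonomy is $\eta_i=(-1)^{\sum_{j\ne i}\lk(i,j)}$.
\end{enumerate}
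\end{lemma}

\begin{proof}
(1) For $i\neq j$, count the pairs of positions in which color $i$ precedes color $j$.
Crossings of types $(i,j)$ and $(j,i)$ change this count by $-1$ and $+1$, and it is
periodic. One period permutes the balls of color $i$ in a single cycle, which gives the
congruence.

(2) Move the factors $\rho_a$ to the end of the product, which rescales the parameters
by units. The recurrence is then closed exactly when $A_\gamma(z)=d$, where each entry
of $d$ is the product of the $\rho_a$ along one ball during one period. Every ball meets
every period, so every diagonal $d$ occurs. The last claim follows from
$\det A_\gamma=(-1)^{\cro}$ and (1).

(3) Let $p$ be the number of crossings $(a,b)$ for a fixed non-loop $a$. Then
$a-\pi^{-1}(a)-1=s(a)+p$, so a frieze has $\rho_a=(-1)^{a-\pi^{-1}(a)+p}$. The product
over color $i$ has exponent $nh_i+\sum_j\cro(i,j)$. Multiplying $x_a$ by
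$(-1)^{(n-h-1)\lfloor a/n\rfloor}$ makes the recurrence closed, and adds $(n-h-1)h_i$
to this exponent. By (1), the exponent of $\mu_i$ is congruent to
\[ \sum_{j\ne i}\lk(i,j)+h_i(h-h_i)+(h+1)h_i\equiv\sum_{j\ne i}\lk(i,j)\pmod2.
\qedhere \]
\end{proof}

\begin{lemma}\label{flags}
Let $g_j=g_{j-1}A_{i_j}(z_j)$ be a chain of bases following $\gamma$.
\begin{enumerate}
\item Each initial span $E^i=\langle u_1,\dots,u_i\rangle$ of the last basis $g_\ell$
is an intersection, prescribed by $\gamma$, of members of the flags $g_jB$. In
particular, $g_\ell$ is determined by the cosets $g_jU$.
\item If $R$ is finite and $d$ is diagonal, then
$\#\{z:A_\gamma(z)\in dU\}=|U|\cdot\#\{z:A_\gamma(z)=d\}$.
\item The scheme $\{z:A_\gamma(z)\in B\}$ is smooth over $\Z$, of relative dimension
$\cro-\binom h2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A block $1,\dots,p$ replaces $E^i$ by $E^{i+1}\cap\langle u_2,\dots,u_h\rangle$ for
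$i\le p$, and fixes $E^i$ for $i>p$. Mark the ball that starts in position $h$. By
induction on the blocks, when it is in position $j$, the $E^i$ with $i\ge j$ are
intersections of the required kind. The marked ball reaches position $1$ within one
period, and from then on all the $E^i$ are of this kind. Finally, $u_i$ is the only
element of $E^i$ in $u_i+\langle u_{i+1},\dots,u_h\rangle$.

(2) The double coset $UA_i(0)U$ is the disjoint union of the $A_i(z)U$. So a chain of
cosets $g_jU$ and a representative of $g_0U$ determine $z$ uniquely. Let $\nu$ be the
number of chains of cosets with $g_\ell U=g_0dU$. There are $|U|\nu$ pairs $(g_0,z)$
with $A_\gamma(z)\in dU$. By (1), each chain has exactly one representative with
$g_0=g_\ell d^{-1}$, so there are $\nu$ pairs with $A_\gamma(z)=d$.

(3) We show that the map $z\mapsto A_\gamma(z)B$ to the flag variety has surjective
differential over every field. Under the trace form, a covector at $g_\ell B$ is a
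nilpotent endomorphism $X$ preserving that flag. It annihilates
$\partial/\partial z_j$ when, in the basis $g_j$ and for $i=i_j$, the coefficient of
$u_{i+1}$ in $Xu_i$ is zero. If this holds and $X$ preserves the flag $g_jB$, then $X$
preserves $g_{j-1}B$. Thus a covector annihilating the image preserves all the flags.
By (1), it is diagonal in the basis $g_\ell$. Being nilpotent, it is zero.
\end{proof}

\subsection{Separating the colors (Theorem \ref{A})}

Let $R$ be as in Section 2, and write $\chi(\mu)=\prod\chi_i(\mu_i)$. By
Lemmas~\ref{basic} and~\ref{flags},
\begin{equation}\label{K}
K_\pi(\chi):=\sum_{z\,:\,A_\gamma(z)\in B}\chi\big(\mu(A_\gamma(z))\big)
=|U|\,|R^\times|^{h-c}\sum_\mu\chi(\mu)F(\mu).
\end{equation}
For a character $\psi=(\psi_1,\dots,\psi_h)$ of $B/U$, let $\mathrm{Ind}(\psi)$ be the
space of functions $f:G\to\C$ with $f(gb)=\psi(b)f(g)$. The operator
\[ (\tau_if)(g)=\sum_{z\in R}f(gA_i(z)) \]
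maps $\mathrm{Ind}(\psi)$ to the space with $\psi_i$ and $\psi_{i+1}$ exchanged. These
operators satisfy the braid relations.

\begin{lemma}\label{square}
If $N(\psi_{i+1}/\psi_i)=|R|$, then $\tau_i^2=|R|$ on $\mathrm{Ind}(\psi)$.
\end{lemma}

\begin{proof}
Put $\theta=\psi_{i+1}/\psi_i$. Displaying only positions $i$ and $i+1$,
\[ (\tau_i^2f)(u,v)=\sum_{z,z'\in R}f\big(u+zv,\ z'u+(1+zz')v\big). \]
If $z'$ is a unit, put $w=z+1/z'$. The summand is $\theta(z')f(-v,u+wv)$, and its sum
over $z'$ with $w$ fixed is zero.

If $z'\in\m$, put $\epsilon=z'/(1+zz')$. The map $(z,z')\mapsto(z,\epsilon)$ permutes
$R\times\m$, and the summand is $\theta(1-z\epsilon)^{-1}f(u,v+\epsilon u)$. For
$\epsilon\ne0$, the group $1+\epsilon R$ contains $U^{m-1}$, on which $\theta$ is
nontrivial, so the sum over $z$ is zero. The terms with $\epsilon=0$ give $|R|f(u,v)$.
\end{proof}

Write $I'$ for the complement of a set of colors $I$. Let $\cro(I,I')$ and $\lk(I,I')$
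denote the sums over $i\in I$ and $j\in I'$.

\begin{lemma}\label{split}
If $N(\chi_i/\chi_j)=|R|$ for all $i\in I$ and $j\in I'$, then
\[ K_\pi(\chi)=|R|^{\cro(I,I')}\,K_{\pi_I}(\chi|_I)\,K_{\pi_{I'}}(\chi|_{I'}). \]
\end{lemma}

\begin{proof}
Let $\psi$ assign to each position the character of its color. Use the basis of
$\mathrm{Ind}(\psi)$ given by functions supported on single cosets. It shows that the
trace of $\tau_\gamma=\tau_{i_1}\cdots\tau_{i_\ell}$ is
$|G/B|\,K_\pi(\chi)\prod_i\chi_i(-1)^{h_i-1}$.

At each stage of $\gamma$, the balls from $I$ and $I'$ are interleaved in some pattern.
Let $w$ be a reduced word for the shuffle that produces this pattern from the one with
$I$ first. Let $i$ be the next letter, and let $w^+$ be the word for the next pattern.
Up to braid moves, there are three cases.
\begin{itemize}
\item The two balls both come from $I$, or both from $I'$. Then $wi=jw$, where $j$
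exchanges the same two balls in the sorted pattern.
\item A ball from $I$ passes a ball from $I'$. Then $wi=w^+$.
\item A ball from $I'$ passes a ball from $I$. Then $w=w^+i$, and Lemma~\ref{square}
gives $\tau_w\tau_i=|R|\,\tau_{w^+}$.
\end{itemize}
The last case occurs $\cro(I,I')$ times. For the initial pattern, which is also the
final one, we get $\tau_w\tau_\gamma=|R|^{\cro(I,I')}\tau_{\gamma'}\tau_w$. Here
$\gamma'$ consists of the words of $\pi_I$ and $\pi_{I'}$, acting on disjoint intervals
of positions. By Lemma~\ref{square}, $\tau_w$ is invertible, so we may compare traces.
Since $A_{\gamma'}(z)$ is block diagonal, the sum for $\gamma'$ factors as claimed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Put $\sigma_\pi(\chi)=|R|^{-D}\sum_\mu\chi(\mu)F(\mu)$. We claim that
\begin{equation}\label{sigma}
\sigma_\pi(\chi)=\prod_{i<j}N(\chi_i/\chi_j)^{-\lk(i,j)}
\prod_{I\in P(\chi)}p_{\pi_I}(q),
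\end{equation}
and argue by induction on $c+m$.

Suppose that the $\chi_i$ do not all agree on $U^{m-1}$. Let $I$ consist of the colors
whose characters agree there with $\chi_1$, so that Lemma~\ref{split} applies. We have
$D=D_I+D_{I'}+2\lk(I,I')$ and
$\binom h2=\binom{h_I}2+\binom{h_{I'}}2+h_Ih_{I'}$, where the subscripts refer to
$\pi_I$ and $\pi_{I'}$. So \eqref{K} gives
$\sigma_\pi=|R|^{-\lk(I,I')}\sigma_{\pi_I}\sigma_{\pi_{I'}}$, and \eqref{sigma} follows
by induction.

Otherwise, divide every $\chi_i$ by $\chi_1$. This changes neither side of
\eqref{sigma}, because $\mu_1\cdots\mu_c=1$. If $m=1$, all the characters are now
trivial, and \eqref{sigma} is \eqref{density}. If $m>1$, the characters descend to
$R/\m^{m-1}$. By Lemma~\ref{flags}(3), passing to this quotient divides $K_\pi(\chi)$ by
$q^{\cro-\binom h2}$. It divides $|R|^D|U||R^\times|^{h-c}$ by the same number, so
$\sigma_\pi(\chi)$ is unchanged. This proves \eqref{sigma}.

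By Lemma~\ref{basic}(3) and Fourier inversion, the number of friezes is
\[ F(\eta)=|R|^D|R^\times|^{-c}\sum_\chi\chi(\eta)\,\sigma_\pi(\chi). \]
Since $\chi(\eta)=\prod_{i<j}(\chi_i(-1)\chi_j(-1))^{\lk(i,j)}$, the theorem follows.
\end{proof}

\subsection{Varying the holonomy}

Now let $R=\C$ and let $\pi$ be uniform. A point of $\Pi_c$ is an $n$-periodic sequence
of vectors $v_a\in V=\C^h$, up to $\mathrm{GL}(V)$, such that every
$\Delta_r=\det(v_r,\dots,v_{r+h-1})$ is nonzero. By Cramer's rule,
\begin{equation}\label{cramer}
\rho_{r+h}=(-1)^{h-1}\Delta_{r+1}/\Delta_r.
\end{equation}
We write $a\in I$ if the color of $a$ lies in $I$. Call $I$ \textbf{tight} if
$z_{a,b}=0$ whenever $a\in I$ and $b\notin I$. Equivalently, the $v_a$ with $a\in I$
span a subspace $W$ of dimension $|I|h_0$.

For $I\ni1$, let $Y_I\subset\Pi_c$ be the locus where the set of colors reachable from
$1$ is $I$. These sets stratify $\Pi_c$, and the closure of $Y_I$ meets only the $Y_J$
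with $J\subset I$. The stratum of the full set is $\Pi_c^\cyc$.

\begin{lemma}\label{strata}
If $|I|=j$, then $Y_I$ is a $T$-equivariant vector bundle of rank $k_0h_0\,j(c-j)$ over
$\Pi_j^\cyc\times\Pi_{c-j}$. The projection preserves the holonomy of each color.
\end{lemma}

\begin{proof}
If $I$ is tight, take the vectors $(v_a)_{a\in I}$ in $W$ and the images of the other
vectors in $V/W$. The two recurrences they satisfy are obtained from \eqref{rec} by
discarding the coefficients that mix $I$ and $I'$. The point lies in $Y_I$ exactly when
the first of them is cyclic. Conversely, any lifts to $W\oplus V/W$ of the
$(c-j)(k_0+h_0)$ vectors in $V/W$ give a point of $\Pi_c$. Two sets of lifts give the
same point exactly when they differ by an element of $\mathrm{Hom}(V/W,W)$.
\end{proof}

The next lemma is the main geometric step. Let $O_I\subset\Pi_c$ be the open set where
$I$ is not tight.

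\begin{lemma}\label{action}
The set $O_I$ has a finite stratification with the following property. For each stratum
$Z$, there are colors $i\in I$ and $j\notin I$ and an algebraic action of $\C^\times$ on
$Z$, under which $\lambda$ multiplies $\mu_i$ by $\lambda$, multiplies $\mu_j$ by
$\lambda^{-1}$, and fixes the other coordinates of $\mu$.
\end{lemma}

\begin{proof}
Let $W$ be the span of the $v_b$ with $1\le b\le h$ and $b\in I$. Let $a\ge1$ be the
least index in $I$ with $v_a\notin W$, so that $h<a\le n$. In the basis
$v_{a-h},\dots,v_{a-1}$, the vectors with index in $I$ span $W$. Hence there is a least
$e\notin I$ with $z:=z_{a,e}\ne0$. The strata are the loci on which $(a,e)$ is constant.
On such a stratum,
\begin{equation}\label{va}
v_a\in u+zv_e+\langle v_{e+1},\dots,v_{a-1}\rangle,\qquad
u\in W\cap\langle v_{a-h},\dots,v_{e-1}\rangle.
\end{equation}
Define $X:V\to V$ by $Xv_e=u$, and by $Xv_b=0$ for the other $b$ with $a-h\le b<a$. This
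map kills $W$ and has image in $W$. So its matrix in the basis $v_1,\dots,v_h$ has zero
diagonal, and we can write $X=X_0+X_1$ with
\[ X_0v_b\in\langle v_1,\dots,v_{b-1}\rangle,\qquad
X_1v_b\in\langle v_{b+1},\dots,v_h\rangle\qquad(1\le b\le h). \]
Both summands kill $W$ and have image in $W$. Given $\lambda$, put $s=(1-\lambda)/z$,
and define an $n$-periodic sequence by
\[ v'_b=\begin{cases}
v_b+sX_0v_b&\text{if }1\le b\le h,\\
v_b+sXv_b&\text{if }h<b<a,\\
v_b&\text{if }a\le b\le n.
\end{cases} \]
Among the vectors with $a-h\le b\le n$, only $v_e$ changes, and $v'_e=v_e+su$. We now
compute the new $\Delta_r$ for $1\le r\le n$.

Suppose that $r\le a-h$. We have $1+sX=(1+sX_0)(1+sX_1)$, and for $r\le h$ the map
$1+sX_1$ fixes $v_r\wedge\dots\wedge v_h$. So the new determinant is obtained by
applying the unipotent map $1+sX$ to all $h$ vectors. It is therefore unchanged.

Suppose that $r>a-h$. The indices beyond $n$, if any, contribute a product
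$v_1\wedge\dots\wedge v_p$ with $p<h$, which $1+sX_0$ fixes. So $\Delta_r$ is unchanged
if $r>e$. If $r\le e$, the determinant involves all of $v_e,\dots,v_a$, and \eqref{va}
shows that it is multiplied by $1-sz=\lambda$.

Thus $v'\in\Pi_c$. By \eqref{cramer}, $\rho_a$ is multiplied by $\lambda$, $\rho_{e+h}$
is multiplied by $\lambda^{-1}$, and the other $\rho_b$ are unchanged. The new point has
the same $W$, $a$, $e$ and $z$, while $u$, $X$ and $X_0$ are multiplied by $\lambda$.
Applying $\lambda'$ next, with parameter $s'$, therefore has total parameter
$s+\lambda s'=(1-\lambda\lambda')/z$. So we have defined an action.
\end{proof}

\begin{prop}\label{constant}
For $\mu:\mathcal N_c\to\TT_0$, each sheaf $R^d\mu_!\Q$ is a local system with unipotent
monodromy.
\end{prop}

\begin{proof}
For a locally closed $Z\subset\Pi_c$, consider the complex $\mathcal K(Z)=R\mu_!\C_Z$ on
$\TT$. We test it in two ways.
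\begin{itemize}
\item For $\alpha\in\C^c$, say that $Z$ \emph{avoids} $\alpha$ if the microsupport of
$\mathcal K(Z)$ nowhere contains the covector $\sum\alpha_i\,d\log\mu_i$.
\item For $\alpha\in(\C^\times)^c$, viewed as the monodromy of a rank one local system
$L_\alpha$, say that $Z$ \emph{avoids} $\alpha$ if $\mathcal K(Z)\otimes L_\alpha$ has no
compactly supported cohomology.
\end{itemize}
The following argument applies to either test. Both conditions have the two-out-of-three
property in distinguished triangles. A vector bundle over a product avoids $\alpha$ if
one factor avoids the corresponding part of $\alpha$, by \cite[\S5.4]{KS} or by the
K\"unneth formula.

A stratum in Lemma~\ref{action} is the product of $\C^\times$ with its slice $\mu_i=1$.
So its complex is pulled back from the quotient of $\TT$ by the corresponding
one-parameter subgroup, and the stratum avoids $\alpha$ whenever $\alpha_i\ne\alpha_j$.
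Consequently,
\begin{equation}\label{avoid}
O_I\text{ avoids }\alpha\quad\text{if }\alpha_i\ne\alpha_j
\text{ for all }i\in I,\ j\notin I.
\end{equation}

We show by induction on $c$ that $\Pi_c^\cyc$ avoids every non-constant $\alpha$. Put
$I=\{i:\alpha_i=\alpha_1\}$. Then $O_I$ avoids $\alpha$, and it is stratified by
$\Pi_c^\cyc$ and the sets $Y_J\cap O_I$ for proper $J\ni1$. If $J\not\subset I$, then
$Y_J\subset O_I$, and $Y_J$ avoids $\alpha$ by Lemma~\ref{strata} and induction. If
$J\subset I$, then $Y_J\cap O_I$ is a vector bundle over
$\Pi_{|J|}^\cyc\times O_{I\smallsetminus J}$, so it avoids $\alpha$ by \eqref{avoid}. The
remaining stratum $\Pi_c^\cyc$ must then avoid $\alpha$ as well.

By the first test, the microsupport of $\mathcal K(\Pi_c^\cyc)$ lies in the conormal
bundle of $\TT_0$. So its cohomology sheaves are local systems on $\TT_0$
\cite[\S5.4]{KS}. By the second test they are unipotent. Otherwise, take the highest
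degree in which a given nontrivial character occurs; twisting by the inverse character
would give a nonzero top cohomology group.

Finally, $\Pi_c^\cyc\to\mathcal N_c$ is a principal torus bundle. Hence there is a
spectral sequence of perverse sheaves on $\TT_0$, with terms
${}^p\mathcal H^i(R\mu_!\C_{\mathcal N_c})\otimes H^j_!(T/\C^\times)$, converging to
${}^p\mathcal H^{i+j}\mathcal K(\Pi_c^\cyc)$. Shifted unipotent local systems form a
Serre subcategory of the perverse sheaves. In the quotient category the limit is zero, but
a nonzero term with $i$ and $j$ maximal would survive. So all the terms vanish there,
which proves the proposition.
\end{proof}

By \cite{Sa}, the sheaves $R^d\mu_!\Q$ are therefore admissible variations of mixed Hodge
structure, with fibers $H^d_!(\mathcal F_c(\mu))$. Their weight graded pieces have
monodromy that is both semisimple and unipotent, so they are constant. In particular,
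$\mathcal P_c$ does not depend on $\mu$.

\subsection{An exact sequence (Theorem \ref{C})}\label{sec:C}

We use equivariant cohomology with compact support in the sense of \cite{BL}. That is,
$H^d_{T,!}(Z)=H^d_!(Z\times^TE)$, where $E=(\C^N\smallsetminus0)^n$ and $N\gg d$. A
factor $\C^\times$ that acts trivially contributes a polynomial ring, with series
$1/(1-q)$. A factor that acts freely contributes a shift of one in degree and zero in
weight, relative to the quotient. We need the following input.

\begin{thm}[\cite{GL,HM,GMV}]\label{input}
The cohomology $H^*_{T,!}(\Pi_c)$ lies in degrees of a single parity. Its series
$\mathsf P$ is $\Cat_c(q,t)/(1-q)^c$ times a monomial in $q^{\pm1/2}$ and $t^{\pm1/2}$.
For $c=1$, one has $\mathcal P_1=\Cat_1$.
\end{thm}

Here \cite{GL} identifies this bigraded space with the Hochschild degree zero part of the
Khovanov--Rozansky homology of the $(k,h)$ torus link. The parity and the series of that
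homology are computed in \cite{HM}, and \cite{GMV} identifies the series with the sum
over $\Gamma$.

\begin{proof}[Proof of Theorem \ref{C}]
\emph{Step 1: adding monodromy variables.}
Let $\Lambda=\Q[y_1,\dots,y_c]$, where each $y_i$ has degree $0$ and weight $-2$. Let
$\mathcal L_s$ be the local system on $\TT$ with fiber $\Lambda/(y)^s$, on which the
$i$th loop acts by $\exp(y_i)$. This is the truncated logarithm sheaf, an admissible
variation of mixed Hodge structure. For a $T$-stable locally closed $Z\subset\Pi_c$, put
\[ \HH^d(Z)=\bigoplus_w\ \varprojlim_s\ \mathrm{gr}^W_w\,
H^d_{T,!}(Z;\mu^*\mathcal L_s). \]
The kernel of $\mathcal L_{s+1}\to\mathcal L_s$ is constant of weight $-2s$, so for fixed
$d$ and $w$ the limit stabilizes. The $\HH^d(Z)$ are graded $\Lambda$-modules. They have
the usual long exact sequences, Thom isomorphisms and K\"unneth formula.

For $Z=\Pi_c$, the parity in Theorem~\ref{input} kills every connecting map in the
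filtration of $\mathcal L_s$ by powers of $(y)$. Hence $\HH^d(\Pi_c)$ is a \emph{free}
$\Lambda$-module on $\mathrm{gr}^WH^d_{T,!}(\Pi_c)$.

\emph{Step 2: the strata.}
By Poincar\'e duality, the compactly supported cohomology of $\TT_0$ with coefficients in
the $\mathcal L_s$ is computed, in the limit, by the Koszul complex of the regular
sequence $\exp(y_i-y_1)-1$, for $i\ge2$. So it is a single copy of
\[ \Lambda/(y_2-y_1,\dots,y_c-y_1), \]
with generator in degree $2(c-1)$ and weight $2(c-1)$.

By Proposition~\ref{constant}, the Leray spectral sequence of $\mathcal N_c\to\TT_0$ with
these coefficients therefore has only one nonzero column. It follows that
$\HH^d(\Pi_c^\cyc)$ is a finite iterated extension of copies of this quotient of
$\Lambda$. Since $T/\C^\times$ acts freely and has dimension $n-1$,
\begin{equation}\label{top}
\mathsf P\big(\HH(\Pi_c^\cyc)\big)
=\frac{(qt)^{(n-1)/2}\,q^{c-1}}{M}\,\mathsf P\big(H^*_!(\mathcal F_c(\mu))\big)
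=\frac{(qt)^{(n-1)/2}\,q^{\delta_c}}{M}\,\mathcal P_c.
\end{equation}
Now apply Lemma~\ref{strata}, together with Step 1 for the second factor. We find that
$\HH^d(Y_I)$ is a finite iterated extension of copies of $\Lambda/(y_i-y_1:i\in I)$. So
\[ G^d_j:=\bigoplus_{|I|=j+1}\HH^d(Y_I)\qquad(0\le j<c) \]
is a finitely generated Cohen--Macaulay module of dimension $c-j$. Here and below, this
phrase allows the zero module.

\emph{Step 3: exactness.}
Let $\Omega_j$ be the union of the $Y_I$ with $|I|>j$. It is open, with $\Omega_0=\Pi_c$
and $\Omega_c=\varnothing$. There are long exact sequences
\[ \cdots\to\HH^d(\Omega_{j+1})\to\HH^d(\Omega_j)\to G^d_j\to
\HH^{d+1}(\Omega_{j+1})\to\cdots. \]
By descending induction, $\HH^d(\Omega_j)$ is finitely generated, of dimension at most
$c-j$. We claim that it is Cohen--Macaulay of dimension $c-j$. For $j=0$, this is Step 1.

Suppose the claim holds for $j$. Then $\HH^d(\Omega_j)$ has no nonzero submodule of
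smaller dimension, so the map to it from $\HH^d(\Omega_{j+1})$ is zero. We obtain short
exact sequences
\begin{equation}\label{short}
0\to\HH^d(\Omega_j)\to G^d_j\to\HH^{d+1}(\Omega_{j+1})\to0.
\end{equation}
The first two terms have depth at least $c-j$, so the third has depth at least $c-j-1$.
This proves the claim for $j+1$. Splicing the sequences \eqref{short} gives an exact
sequence
\begin{equation}\label{long}
0\to\HH^d(\Pi_c)\to G_0^d\to G_1^{d+1}\to\cdots\to G_{c-1}^{d+c-1}\to0.
\end{equation}

If the first term of \eqref{short} vanishes, then so do the other two, since they are
isomorphic and cannot have different dimensions. So all of \eqref{long} vanishes for $d$
of one parity. By \eqref{top}, $H^*_!(\mathcal F_c(\mu))$ lies in degrees of a single
parity. The top compactly supported cohomology of a complex variety has even degree, so
this parity is even.

\emph{Step 4: Hilbert series.}
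Put $Z_0=1$ and
\[ Z_c=q^{-\delta_c}(qt)^{-(n-c)/2}\,\mathsf P\big(\HH(\Pi_c)\big). \]
Take the alternating sum of the series in \eqref{long}. There are $\binom{c-1}{j-1}$
strata with $|I|=j$, and each enters with the factor $(-1)^{j-1}(qt)^{-(j-1)/2}$. Its
Thom class contributes $q^{k_0h_0j(c-j)}$. Using \eqref{top} and
Example~\ref{uniform}, we get
\[ Z_c=\sum_{j=1}^c\binom{c-1}{j-1}\frac{(-1)^{j-1}\mathcal P_j}{M}\,Z_{c-j}. \]
This recursion is equivalent to
\begin{equation}\label{exp}
\sum_{c\ge0}Z_c\frac{x^c}{c!}
=\exp\left(\sum_{c\ge1}\frac{(-1)^{c-1}\mathcal P_c}{M}\,\frac{x^c}{c!}\right).
\end{equation}

It remains to show that $M^cZ_c=\Cat_c$. By Step 1 and Theorem~\ref{input}, this holds up
to a monomial. By \eqref{exp}, $M^cZ_c\equiv\Cat_1^c$ modulo $M$. So it suffices to check
that $\Cat_c$ also agrees with $\Cat_1^c$ at $t=1$ and at $q=1$.

Splitting $\Gamma$ into residue classes modulo $c$ identifies it with a $c$-tuple of
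cofinite sets stable under $k_0$ and $h_0$. The area is additive, which settles $t=1$.
Each of the $c$ sets is a translate of one of finitely many sets. Only the tuples whose
translations are far apart contribute to the pole of order $c$ at $q=1$. For such a
tuple, $\mathrm{codinv}(\Gamma)$ is the sum of the $c$ individual values plus
$k_0h_0\binom c2$. Since $\delta_c=c\delta_1+k_0h_0\binom c2$, this settles $q=1$.
\end{proof}

\subsection{Generating functions (Theorems \ref{B} and \ref{D})}

\begin{proof}[Proof of Theorem \ref{B}]
We have just shown that
\[ \mathsf P\big(H^*_{T,!}(\Pi_c)\big)
=q^{\delta_c}(qt)^{(n-c)/2}\,\Cat_c(q,t)/(1-q)^c. \]
The variety $\Pi_c$ is stratified over $\Z$ by products of tori and affine spaces; see
\cite{GL}. So the Euler characteristic of $H^*_{T,!}(\Pi_c)$, graded by weight, is
$|\Pi_c(\F_q)|/(1-q)^n$. Setting $t=q^{-1}$ and using \eqref{density}, we get
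\[ q^{\delta_c}p_\pi(q)=\Cat_c(q,q^{-1}). \]

For $0\le j<m$, let $P_j$ be the partition of the colors according to the restrictions
of the $\chi_i$ to $U^j$. By Example~\ref{uniform}, formula \eqref{sigma} becomes
\[ |R|^{\delta_c}\sigma_\pi(\chi)=\prod_{I\in P_0}\Cat_{|I|}(q,q^{-1})\
\prod_{j=1}^{m-1}\prod_{I\in P_j}q^{\delta_{|I|}}. \]
A character of $U^1$ has $q-1$ extensions to $U^0$. For $1\le j<m$, a character of
$U^{j+1}$ has $q$ extensions to $U^j$. By the product rule for exponential generating
functions, the sum of the displayed expression over all $\chi$ is the coefficient of
$x^c/c!$ in $\Phi_m$. This proves the theorem when $\eta=1$ in $R$.

Otherwise every $\eta_i$ is $-1$, and $-1\in U^e\smallsetminus U^{e+1}$. This is the
modified case. The factor $\chi(\eta)$ replaces $x$ by $\theta(-1)x$ in the series
attached to each character $\theta$ of $U^e$. Among the extensions to $U^e$ of any
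character of $U^{e+1}$, each sign $\theta(-1)$ occurs equally often. This gives the
stated modification.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
Take $(k_0,h_0)=(r-1,1)$ and $c=h$, so that $n=rh$. The word
$\gamma=(1,2,\dots,h-1)^{rh}$ is braid equivalent to $2r$ half twists. The matrices of
one half twist run once through the unitriangular matrices with their columns reversed.
So $A_\gamma(z)=d$ is the equation $S_1\cdots S_{2r}=d$, and the rescalings that fix the
$\rho_a$ act by diagonal conjugation.

By the proof of Lemma~\ref{strata} and Lemma~\ref{basic}(2), a tight set $I$ satisfies
$\prod_{i\in I}\mu_i=1$. The genericity of $d$ therefore makes every point cyclic. Hence
$\mathcal M_{h,r}\cong\mathcal F_h(\mu(d))$.

For these parameters, $\Cat_h=\langle\nabla^{r-1}p_1^h,e_h\rangle$ by \cite{GH,CM}, where
$\nabla\widetilde H_\lambda=T_\lambda\widetilde H_\lambda$. The Macdonald--Cauchy identity
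gives
\[ \frac{p_1^h}{M^h}=\sum_{|\lambda|=h}
\frac{\langle\widetilde H_\lambda,p_1^h\rangle}{w_\lambda}\,\widetilde H_\lambda. \]
Since $\langle\widetilde H_\lambda,e_h\rangle=T_\lambda$, it follows that
\[ \frac{\Cat_h}{M^h}=\sum_{|\lambda|=h}
\frac{T_\lambda^{\,r}\langle\widetilde H_\lambda,p_1^h\rangle}{w_\lambda}. \]
Theorem~\ref{C} now says that $\mathcal P_h=\mathbb H_{h,r}$. Finally,
$\delta_h-h+1=\frac12\dim\mathcal M_{h,r}$, and substituting $q=uv^2$ and $t=u^{-1}$
gives the formula.
\end{proof}

\end{document}
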